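# Scaling limits of the heat equation with long-range random potentials in all dimensions, and the collapse of the Hermite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the heat equation on $\mathbb R^d$ with potential $\varepsilon^{-\gamma}\Phi(g(x/\varepsilon))$, where $\Phi$ is a polynomial and $g$ is a Gaussian field whose correlations decay like $|x|^{-\alpha}$. For every $d$, every $\Phi$ and every irrational $\alpha<d$, we determine the behaviour for all $0<\gamma<2$. Rational $\alpha$ are covered under a non-resonance condition. Below a critical exponent the equation homogenises. At that exponent it converges to a renormalised parabolic Anderson model driven by Hermite noise or white noise. Above it there is no non-zero continuous limit. The driving noise need not be the scaling limit of the potential: the equation can generate a noise of lower Hermite rank, which then takes over.

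## 1. Introduction

Let $d\ge1$ and $0<\alpha<d$. Let $g$ be a centred stationary Gaussian field on $\mathbb R^d$ with continuous paths and covariance $R$, with $R(0)=1$. We assume that $R$ is smooth for $|x|>1$ and that
$$\lim_{|x|\to\infty}|x|^\alpha R(x)=1,\qquad |\nabla^nR(x)|\le C_n|x|^{-\alpha-n}\quad(|x|>1,\ n\ge0).\tag{R}$$
An example is $R(x)=(1+|x|^2)^{-\alpha/2}$. Let $\Phi=\sum_{n\ge m}a_nH_n$ be a polynomial of Hermite rank $m\ge1$, where the $H_n$ are the monic Hermite polynomials. For bounded continuous $\varphi$, consider
$$\partial_tu_\varepsilon=\Delta u_\varepsilon+\big(\lambda_\varepsilon\Phi(g(x/\varepsilon))-C_\varepsilon\big)u_\varepsilon,\qquad u_\varepsilon(0)=\varphi.\tag{1}$$
Solutions are defined by the Feynman–Kac formula. The deterministic constant $C_\varepsilon$ only multiplies the solution by $e^{-C_\varepsilon t}$.

The limit of the potential itself is classical [3, 6, 20]. For $k\alpha<d$,
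$$\xi_{k,\varepsilon}:=\varepsilon^{-k\alpha/2}H_k(g(\cdot/\varepsilon))$$
converges in law to the *Hermite noise* $\xi_k$. Here $\xi_0=1$, $\xi_1$ is Gaussian with covariance $|x-x'|^{-\alpha}$, and $\xi_k$ is its $k$-th Wick power. The noise $\xi_2$ is the Rosenblatt noise. Put $\gamma_1=\frac12\min(m\alpha,d)$. Then $\varepsilon^{-\gamma_1}\Phi(g(\cdot/\varepsilon))$, divided by $|\log\varepsilon|^{1/2}$ if $m\alpha=d$, converges to
$$\Xi_1=a_m\xi_m\quad(m\alpha<d),\qquad \Xi_1=\sigma W\quad(m\alpha\ge d),$$
where $\sigma>0$ and $W$ is a white noise independent of the $\xi_k$.

### Previous results

- Lechiheb [15] proved that $u_\varepsilon$ converges to the solution driven by $\Xi_1$ when $d=1$ and $m\alpha<1$, under spectral hypotheses in place of (R). He lists higher dimensions and the case $m\alpha=1$ as open.
- In higher dimensions, Bal [2] and Komorowski–Nieznaj [13] treat Gaussian potentials. Gu–Bal [10] treat imaginary potentials of rank one. These stochastic limits all have decay exponent below $2$, where no renormalisation is needed.
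- The renormalised equation with *Gaussian* noise was constructed by Hairer–Labbé [11] for white noise in $d=2,3$. For the full subcritical range, see Matsuda–van Zuijlen [16] for the operator and Ferdinand–Mackowiak–Minguella [8] for the equation on $\mathbb R^d$.
- For non-Gaussian noise, there is an invariance principle in $d=2$ [5], and there are general renormalisation theorems under cumulant bounds [4] or a spectral gap inequality [12]. Weak universality for reaction–diffusion models with long-range noise is studied in [9].

These results suggest that (1) converges to the equation driven by $\Xi_1$ whenever $\Xi_1$ is subcritical, that is, whenever $\gamma_1<2$. We show that this is false in general and find the correct statement. To our knowledge, no Hermite-driven limit of (1) was known for $d\ge2$ and $m\ge2$.

### The critical exponent

Fix a smooth radial probability density $S$ supported in the unit ball, and put $S_r=r^{-d}S(\cdot/r)$. Let $G$ be the fundamental solution of $-\Delta$, and set
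$$G_r=G-G*S_r,\qquad K_r=r\partial_rG_r .$$
By the mean value property, $G_r$ is non-negative, increases with $r$, and is supported in $\{|x|\le r\}$. Also $\|G_r\|_{L^1}=cr^2$ and $K_r=r^{2-d}K_1(\cdot/r)$ with $K_1\in C_c^\infty$. We identify these kernels with convolution operators.

Given potentials $V_1,V_2,\dots$, acting by multiplication, define
$$T_{i,r}=\sum_{p\ge1}\ \sum_{i_1+\dots+i_p=i}V_{i_1}G_rV_{i_2}\cdots G_rV_{i_p}.\tag{2}$$
Take $V_1=\Phi(g+h)$ with $h\in\mathbb R$, and take constants $V_j=c_j$ for $j\ge2$. Define numbers $b_{i,k}(r)$ and $y_k$ by
$$\mathbb E\,(T_{i,r}1)(0)=\sum_k b_{i,k}(r)h^k,\qquad y_k=2-k\alpha/2 .$$
By Wick's formula, the $b_{i,k}(r)$ are explicit integrals of products of $G_r$ and $R$.

Start from $\theta_1=\max(0,2-\gamma_1)$. For $i=2,3,\dots$, as long as $i\theta_{i-1}<2$, do the following.

1. Choose $c_i$ so that $b_{i,0}(r)\to0$ as $r\to\infty$.
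2. For each $k$ with $y_k>i\theta_{i-1}$, put $b_{i,k}=\lim_{r\to\infty}b_{i,k}(r)$.
3. Let $\theta_i$ be the maximum of $\theta_{i-1}$ and of the numbers $y_k/i$ for which $b_{i,k}\ne0$.

Proposition 7 shows that these limits exist. Put
$$\theta_*=\sup_i\theta_i,\qquad \gamma_c=2-\theta_* .$$
If $\theta_*>0$, the recursion stops after finitely many steps. Let $i_*$ then be the first $i$ with $\theta_i=\theta_*$, and define the *effective noise*
$$\Xi=\Xi_1\ \text{ if }i_*=1,\qquad \Xi=b_{i_*,k_*}\,\xi_{k_*}\ \text{ if }i_*>1,\text{ where }y_{k_*}=i_*\theta_* .$$
In the second case $1\le k_*<m$. The non-resonance condition is:

**(NR)** $b_{i,k}(r)$ has a finite limit whenever $i>i_*$, $k\ge1$ and $y_k=i\theta_*$.

If $\alpha$ is irrational there is no such pair $(i,k)$, so (NR) holds for every $\Phi$.

### Results

Spaces of continuous functions carry the topology of locally uniform convergence.

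**Theorem 1.**

(i) Let $\lambda_\varepsilon=\varepsilon^{-\gamma}$ with $0<\gamma<\gamma_c$. For suitable $C_\varepsilon$, $u_\varepsilon\to e^{t\Delta}\varphi$ in probability in $C([0,\infty)\times\mathbb R^d)$.

In (ii) and (iii), assume $\gamma_c<2$ and (NR).

(ii) Let $\lambda_\varepsilon=\varepsilon^{-\gamma_c}$, divided by $|\log\varepsilon|^{1/2}$ if $i_*=1$ and $m\alpha=d$. For suitable $C_\varepsilon$, $u_\varepsilon$ converges in law in $C([0,\infty)\times\mathbb R^d)$ to a renormalised solution $u$ of $\partial_tu=\Delta u+\Xi u$. Precisely, $u$ is the limit in probability, as $\ell\to0$, of the solutions with smooth potentials
$$S_\ell*\Big(\Xi+\sum_{k:\ y_k\ge(i_*+1)\theta_*}C_k(\ell)\,\xi_k\Big),\tag{3}$$
where the $C_k(\ell)$ are deterministic. For $\varphi\equiv1$, $u$ is not deterministic.

(iii) Let $\lambda_\varepsilon=\varepsilon^{-\gamma}$ with $\gamma_c<\gamma<2$. Whatever the constants $C_\varepsilon$, the only possible subsequential limit in law of $u_\varepsilon$ in $C((0,\infty)\times\mathbb R^d)$ is zero.

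In the main cases the answer is explicit.

**Theorem 2.** Let $\alpha<\min(d,4)$, rational or not. If $\gamma_1\ge1+\alpha/4$, put
$$b=2\sum_{n\ge m}(n+1)!\,a_na_{n+1}\int_{\mathbb R^d}G\,R^n .$$
In each of the following cases, (NR) holds.

(a) If $\gamma_1<1+\alpha/4$, then $\gamma_c=\gamma_1$ and (3) equals $S_\ell*\Xi_1+C_0(\ell)$.

(b) If $\gamma_1>1+\alpha/4$ and $b\ne0$, then $\gamma_c=1+\alpha/4$ and (3) equals $S_\ell*(b\xi_1)+C_0(\ell)$.

(c) If $\gamma_1=1+\alpha/4$, then $\gamma_c=\gamma_1$ and (3) equals $S_\ell*(\Xi_1+b\xi_1)+C_0(\ell)$.

Case (a) contains every $\Phi$ in dimensions $1$ and $2$, including the borderline $m\alpha=d$. The integrals in $b$ are positive, so $b\ne0$ for generic $\Phi$ of degree greater than $m$.

For example, let $d=3$ and $\Phi=H_2+H_3$.

| Range of $\alpha$ | Limit of the potential | Noise driving the limit of $u_\varepsilon$ | $\gamma_c$ |
|---|---|---|---|
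| $(0,4/3)$ | Rosenblatt | Rosenblatt | $\alpha$ |
| $(4/3,3/2)$ | Rosenblatt | long-range Gaussian | $1+\alpha/4$ |
| $[3/2,2)$ | white | long-range Gaussian | $1+\alpha/4$ |
| $(2,3)$ | white | white | $3/2$ |

Thus the invariance principle can fail in $d=3$ even for a potential with integrable correlations and all moments, which itself converges to white noise.

**Theorem 3.** Let $\Phi=H_m$ with $m\ge2$, and let $R\ge0$. Then
$$\gamma_c=\min\Big\{\frac{m\alpha}2,\ \frac d2,\ 1+\frac\alpha2,\ \frac43+\frac\alpha6,\ 2\Big\},$$
where the fourth entry is omitted for even $m$. Suppose the minimum is below $2$ and is attained by exactly one entry. Then (NR) holds, $C_k=0$ for $k\ge1$, and $\Xi$ is a non-zero multiple of $\xi_m$, $W$, $\xi_2$ or $\xi_1$, respectively.

In particular, $\Phi=H_2$ gives the Rosenblatt-driven equation in the whole range $2\alpha<\min(d,4)$.

We do not treat $\gamma\ge2$. Where (NR) fails, we prove only part (i) of Theorem 1. This happens, for instance, for $\Phi=H_4$, $\alpha=2/3$, $d\ge3$, where $b_{2,2}(r)$ grows like $\log r$.

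**Mechanism and method.** The slowly varying part of $g$ acts locally as a shift $h$. The homogenised constant produced by the small scales depends on $h$, so it is itself a long-range random potential. The $b_{i,k}$ are its Taylor coefficients. Bai and Taqqu [1] showed that the Hermite rank is unstable under external shifts. Here the equation lowers the rank without any perturbation.

We use the flow equation of Polchinski [18], following the renormalisation group approach to singular SPDEs of Kupiainen [14] and Duch [7]. We also use a ground state transform in the spirit of [11, 16]. The main new estimate is Lemma 5(c). It shows that any local symmetric operator built from $g$ acts at large scales as a combination of the $H_k(g)$.

Constants in $\lesssim$ never depend on $\varepsilon$ or on length scales. We write $D(z,r)$ for a ball and $\langle f,\psi\rangle=\int f\psi$.

## 2. Local operators

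A *polynomial functional* is a finite sum
$$Y=\sum_k\int :\!g(x_1)\cdots g(x_k)\!:\ \mu_k(dx),$$
where the kernels $\mu_k$ are symmetric, finite, compactly supported signed measures. Wick products are polynomials in the values of $g$. So $Y$ is defined for every continuous function $g$, and this map determines the $\mu_k$. All degrees below are bounded.

Let $R_0$ have Fourier transform $|\omega|^{\alpha-d}(1+|\omega|^2)^{-d}$, and put $\tilde R=R+R_0$. Then $\tilde R$ is bounded and satisfies the derivative bounds in (R). Define
$$(\mu,\mu')=\iint\prod_{l=1}^k\tilde R(x_l-x_l')\,\mu(dx)\mu'(dx'),\qquad \|\mu\|^2=(\mu,\mu),\qquad \|Y\|_*^2=\sum_k\|\mu_k\|^2 .$$
Then
$$\|Y\|_{L^p(\mathbb P)}\lesssim\|Y\|_*\quad(p<\infty),\qquad \|YY'\|_*\lesssim\|Y\|_*\|Y'\|_* .\tag{4}$$
The first bound is hypercontractivity, since $R\le\tilde R$ as quadratic forms. For the second, Wick's product formula writes the kernels of $YY'$ as symmetrised contractions of $\mu_k\otimes\mu'_{k'}$ with $R$. The form $R$ has norm at most one on the Hilbert space defined by $\tilde R$. So each contraction has norm at most $\|\mu_k\|\|\mu'_{k'}\|$.

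**Lemma 4.** Let $s\ge1$. Let $\mu$ and $\mu'$ be supported in $D(z,Cs)^k$ and $D(z',Cs)^k$. Then
$$\Big|\int d\mu\Big|\lesssim s^{k\alpha/2}\|\mu\|,\qquad |(\mu,\mu')|\lesssim(1+|z-z'|/s)^{-k\alpha}\|\mu\|\|\mu'\| .$$
If both measures annihilate affine functions, the exponent $-k\alpha$ improves to $-k\alpha-4$.

*Proof.* Translate $z$ to $0$. Let $\Psi$ be smooth and supported in a fixed bounded set. By Cauchy–Schwarz in Fourier variables and $s\ge1$,
$$\Big|\int\Psi(x/s)\,\mu(dx)\Big|^2\lesssim s^{k\alpha}\|\mu\|^2\int|\hat\Psi|^2\prod_l|\omega_l|^{d-\alpha}(1+|\omega_l|^2)^d\,d\omega\lesssim s^{k\alpha}\|\mu\|^2\|\Psi\|_{C^n}^2\tag{5}$$
for some $n=n(k,d)$. Taking a cutoff function for $\Psi$ gives the first bound.

For the second we may assume that $\rho=|z-z'|$ exceeds a large multiple of $s$. Centre both measures at the origin. Apply (5) in $2k$ variables to $\mu\otimes\mu'$ and to a cut-off version of
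$$\Psi(x,x')=\prod_l\tilde R\big(z-z'+s(x_l-x_l')\big).$$
Its derivatives of order $j$ are $O(\rho^{-k\alpha}(s/\rho)^j)$, which gives the bound.

If both measures annihilate affine functions, first subtract from $\Psi$ its affine Taylor polynomial in $x$, and then do the same in $x'$. This leaves the integral unchanged, and the remainder has $C^n$ norm $O(\rho^{-k\alpha}(s/\rho)^4)$. ∎

By an *operator* we mean a linear combination, or an integral over a parameter, of products of two kinds of factors:

- multiplication by $H_n(g)$ or by $S_L*H_n(g)$;
- convolution with $G_s$ or $K_s$.

It is *$r$-local* if all the lengths $L,s$ that occur are at most $r$. In that case $(Tf)(x)$ depends only on $f$ and $g$ in $D(x,Cr)$. Operators are covariant under translations and under $x\mapsto-x$. We abbreviate multiplication by $H_k(g)$ to $H_k$.

Define
$$\|T\|_r=\sup\ r^{2-d}\,\|\langle f,T\psi\rangle\|_* .$$
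The supremum is over $f,\psi$ bounded by $1$ and with Lipschitz constant at most $1/r$, with $f$ supported in a ball of radius $r$. By a partition of unity, allowing radius $Cr$ costs only a constant factor.

Let $q_k(T)$ be the total mass of the $k$-th kernel of $(T1)(0)$. Equivalently, it is the coefficient of $h^k$ in $\mathbb E(T1)(0)$ after $g$ is replaced by $g+h$.

If $|f|\le1$ and $f$ is supported in a ball of radius $Cr$ with $r\ge1$, integrating $|\tilde R|^k$ gives
$$r^{2-d}\|\langle f,H_k(g)\rangle\|_*\lesssim r^{2-\min(k\alpha,d)/2},\tag{6}$$
with an extra factor $\log(2+r)^{1/2}$ if $k\alpha=d$. In particular $\|H_k\|_r\lesssim r^{y_k}$ when $k\alpha<d$.

Call $\beta$ *admissible* if $\beta>\max(0,2-d/2)$ and $\beta\notin\{y_k:k\ge0\}$. For such $\beta$, $y_k>\beta$ implies $k\alpha<d$.

**Lemma 5.** Let $T,T'$ be $s$-local, with $s\ge1$.

(a) $\|TK_sT'\|_s\lesssim\|T\|_s\|T'\|_s$.

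(b) $|q_k(T)|\lesssim s^{-y_k}\|T\|_s$.

(c) For each admissible $\beta$ there is $\beta'<\beta$ such that, if $T$ is symmetric and $r\ge s$,
$$\Big\|T-\sum_{y_k>\beta}q_k(T)H_k\Big\|_r\lesssim(r/s)^{\beta'}\|T\|_s .$$

*Proof.* (a) Let $\chi$ be a cutoff at scale $s$, equal to $1$ on a sufficiently large ball around the support of $f$. Put $e_\omega(x)=e^{\mathrm i\omega\cdot x/s}$. By locality and Fourier inversion,
$$\langle f,TK_sT'\psi\rangle=\frac{s^{2-d}}{(2\pi)^d}\int\hat K_1(\omega)\,\langle f,Te_\omega\rangle\,\langle\chi e_{-\omega},T'\psi\rangle\,d\omega .$$
Now use (4) and $\int|\hat K_1|(1+|\omega|)^2<\infty$.

(b) The $k$-th kernel of $\langle f,T1\rangle$ has mass $q_k(T)\int f$. Apply Lemma 4 with $f$ a bump function at scale $s$.

(c) Let $P=T-\sum_{y_k>\beta}q_k(T)H_k$. By (b) and (6), $\|P\|_s\lesssim\|T\|_s$. Let $f,\psi$ be test functions at scale $r$. Let $(\chi_z)_{z\in s\mathbb Z^d}$ be a smooth partition of unity at scale $s$. By symmetry,
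$$2\langle f,P\psi\rangle-2\langle f\psi,P1\rangle=\sum_z\Big(\langle\chi_zf,P\psi\rangle+\langle\chi_z\psi,Pf\rangle-\langle\chi_zf\psi,P1\rangle-\langle\chi_z,P(f\psi)\rangle\Big).$$
The $z$-th term is unchanged when $f,\psi$ are replaced by $f-f(z)$, $\psi-\psi(z)$. On $D(z,Cs)$ these are $O(s/r)$ times test functions at scale $s$. So the term has norm $\lesssim(s/r)^2s^{d-2}\|P\|_s$. There are $O((r/s)^d)$ non-zero terms, so the sum has norm $\lesssim r^{d-2}\|P\|_s$.

It remains to bound
$$\langle f\psi,P1\rangle=\sum_zY_z,\qquad Y_z=\langle\chi_zf\psi,P1\rangle,\qquad \|Y_z\|_*\lesssim s^{d-2}\|P\|_s .$$
If $y_k>\beta$, the $k$-th kernel of $(P1)(0)$ has mass zero and is even. It therefore annihilates affine functions. So does the $k$-th kernel of $Y_z$, which is an integral of its translates.

Put $e=k\alpha+4$ if $y_k>\beta$, and $e=k\alpha$ otherwise. Sum the bound of Lemma 4 over $z,z'$. The $k$-th kernel of $r^{2-d}\sum_zY_z$ then has norm
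$$\lesssim(r/s)^{2-\min(e,d)/2}\log(2+r/s)^{1/2}\,\|P\|_s .$$
The exponent is $\max(y_k-2,2-d/2)$ if $y_k>\beta$, and $\max(y_k,2-d/2)$ otherwise. In both cases it is less than $\beta$. ∎

**Lemma 6.** Let $\beta$ be admissible and $1\le L\le\Lambda\le\infty$. Suppose that $T_r=T_L+\int_L^rQ_s\,ds/s$ for $L\le r\le\Lambda$, where $T_L$ is $L$-local, $Q_s$ is $s$-local, both are symmetric, and
$$\|T_L\|_L\le AL^\beta,\qquad\|Q_s\|_s\le As^\beta .$$
For $y_k>\beta$, let $p_k=q_k(T_\Lambda)$. If $\Lambda=\infty$ this means the limit, which exists. Then
$$|q_k(T_r)-p_k|\lesssim Ar^{\beta-y_k},\qquad\Big\|T_r-\sum_{y_k>\beta}p_kH_k\Big\|_r\lesssim Ar^\beta .$$

*Proof.* By Lemma 5(b), $|q_k(Q_s)|\lesssim As^{\beta-y_k}$. Integrating over $[r,\Lambda]$ gives the first bound. By Lemma 5(c),
$$\Big\|T_r-\sum_{y_k>\beta}q_k(T_r)H_k\Big\|_r\lesssim A(r/L)^{\beta'}L^\beta+A\int_L^r(r/s)^{\beta'}s^\beta\frac{ds}s\lesssim Ar^\beta .$$
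Combine the two bounds using (6). ∎

## 3. The flow

The operators (2) are symmetric. Differentiating (2) gives the flow equation
$$r\partial_rT_{i,r}=Q_{i,r}:=\sum_{j=1}^{i-1}T_{j,r}K_rT_{i-j,r}.\tag{7}$$
Write $\bar T_{i,r},\bar Q_{i,r}$ for the case $V_1=\Phi(g)$, $V_j=c_j$. Then $b_{i,k}(r)=q_k(\bar T_{i,r})$.

**Proposition 7.** The recursion in Section 1 is well defined, and the steps performed are those with $i\theta_*<2$. At step $i$, for all small $\eta>0$, $\beta=i\theta_{i-1}+\eta$ and $r\ge1$,
$$\Big\|\bar T_{i,r}-\sum_{y_k>\beta}b_{i,k}H_k\Big\|_r\lesssim r^\beta,\qquad\|\bar T_{i,r}\|_r\lesssim r^{i\theta_i+\eta}.\tag{8}$$

*Proof.* The second bound holds for $i=1$ by (6). If it holds at all orders below $i$, Lemma 5(a) gives $\|\bar Q_{i,s}\|_s\lesssim s^\beta$. For small $\eta$, $\beta$ is admissible, and $y_k>\beta$ is equivalent to $y_k>i\theta_{i-1}$.

Lemma 6 with $L=1$, $\Lambda=\infty$ gives the limits $b_{i,k}$ and the first bound. The constant $c_i$ only shifts $b_{i,0}$, so we can make $b_{i,0}=0$. The second bound then follows from (6) and the definition of $\theta_i$.

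Finally, $i\theta_i<2$ at every step performed, because $y_k<2$ for $k\ge1$. This gives the claim about the steps. ∎

**Standing notation.** Fix $\theta\in(0,2)$ with $\theta\ge\theta_1$. Put $\delta=\varepsilon^2\lambda_\varepsilon=\varepsilon^\theta$, divided by $|\log\varepsilon|^{1/2}$ if $\theta=\theta_1$ and $m\alpha=d$. Let
$$N=\lfloor2/\theta\rfloor,\qquad\mathcal I=\{(i,k):2\le i\le N,\ k\ge0,\ y_k\ge i\theta\}.$$
Choose $\kappa_0<\kappa_1<\kappa_2<\theta$ so close to $\theta$ that $\theta-\kappa_0<1$, that $(N+1)\kappa_0>2$, and that no $y_k$ lies in $[i\kappa_0,i\theta)$ for $i\le N$. Then $(i+1)\kappa_0>i\theta$ for $i\le N$. In particular $i\kappa_1$ and $i\kappa_2$ are admissible for $2\le i\le N$.

We compare two kinds of potential $V=V_1+\dots+V_N$.

- The *original model* has $V_1=\delta\Phi(g)$ and constant $V_2,\dots,V_N$. For it we put $L=1$.
- The *mollified model* has a parameter $\ell\in[\varepsilon,1]$. We put $L=\ell/\varepsilon$ and
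$$V_1=\delta\,S_L*\Phi(g),\qquad V_i=\sum_{k:(i,k)\in\mathcal I}c_{i,k}\,\varepsilon^{y_k}S_L*H_k(g).$$

In the original model, $V_i$ for $i\ge2$ also has this form, with $c_{i,k}=0$ for $k\ge1$. The *couplings* of a model are
$$J_{i,k}=\varepsilon^{-y_k}q_k(T_{i,1/\varepsilon}),\qquad(i,k)\in\mathcal I .$$
The difference $J_{i,k}-c_{i,k}$ depends only on $V_1,\dots,V_{i-1}$. So for each $\ell$ there is exactly one mollified model with prescribed couplings.

**Proposition 8.** For models with uniformly bounded couplings, $i\le N$ and $0<r\le1/\varepsilon$,
$$\|T_{i,r}\|_r\lesssim(\varepsilon r)^{i\kappa_2}.\tag{9}$$
If the couplings of an original model $T$ and a mollified model $T'$ differ by at most $\varrho$, then
$$\|T_{i,r}-T'_{i,r}\|_r\lesssim(\varrho+\ell^{\kappa_2-\kappa_1})(\varepsilon r)^{i\kappa_1}.\tag{10}$$
At order $i$, only the hypotheses on couplings of order at most $i$ are needed.

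*Proof.* We prove (9) by induction on $i$, together with
$$L^2\|V_i(0)\|_*\lesssim(\varepsilon L)^{i\kappa_2}.\tag{11}$$
Since $i\kappa_2<2$, (11) implies $r^2\|V_i(0)\|_*\lesssim(\varepsilon r)^{i\kappa_2}$ for $r\le L$. By (4) and $\|G_r\|_{L^1}=cr^2$, each term of (2) has norm $\lesssim\prod_jr^2\|V_{i_j}(0)\|_*$. So (11) at orders up to $i$ implies (9) for $r\le L$.

For $i=1$, (6) gives (11). It also gives $\|V_1\|_r\lesssim(\varepsilon r)^\theta$ for $L\le r\le1/\varepsilon$.

Let $i\ge2$ and $\beta=i\kappa_2$. By induction and Lemma 5(a),
$$\|T_{i,L}-V_i\|_L\lesssim(\varepsilon L)^\beta,\qquad\|Q_{i,s}\|_s\lesssim(\varepsilon s)^\beta\quad(L\le s\le1/\varepsilon).$$
By Lemma 5(b) and (7), for $(i,k)\in\mathcal I$,
$$\varepsilon^{y_k}|J_{i,k}-c_{i,k}|=|q_k(T_{i,1/\varepsilon}-V_i)|\lesssim(\varepsilon L)^\beta L^{-y_k}.$$
Hence $|c_{i,k}|(\varepsilon L)^{y_k}\lesssim(\varepsilon L)^\beta$, and (6) gives (11). Lemma 6 with $\Lambda=1/\varepsilon$ and $p_k=\varepsilon^{y_k}J_{i,k}$ then gives (9) for $r\ge L$.

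We turn to (10), with $L=\ell/\varepsilon$. For $r\le L$ it follows from (9). For $i=1$ and $r\ge L$, use (6) and $|f\psi-S_L*(f\psi)|\lesssim L/r$. This gives the bound
$$(L/r)(\varepsilon r)^\theta\le\ell^{\kappa_2-\kappa_1}(\varepsilon r)^{\kappa_1}.$$
For $i\ge2$, induction and Lemma 5(a) bound $\|Q_{i,s}-Q'_{i,s}\|_s$ by the right side of (10) at $r=s$. Apply Lemma 6 to $T_i-T_i'$ on $[L,1/\varepsilon]$ with $\beta=i\kappa_1$. ∎

## 4. From operators to solutions

We now pass to macroscopic units. The potential becomes $\varepsilon^{-2}V(\cdot/\varepsilon)$, and the scale $r$ becomes $s=\varepsilon r$. We keep the names $V$ and $T_{i,s}$. Formulas (2) and (7) and the norms are invariant under this change. The original model is now the potential in (1).

Put $|f|_s=\sum_{j\le d+2}s^j\|\nabla^jf\|_\infty$. For $s\le1$ define the random variable
$$M_{i,s}=\sup\ s^{2-d}|\langle f,T_{i,s}\psi\rangle| .$$
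The supremum is over $|f|_s,|\psi|_s\le1$, with $f$ supported in a ball of radius $s$ inside $D(0,5s^{-2})$. Then
$$\|M_{i,s}\|_{L^p}\lesssim s^{-3d/p}\|T_{i,s}\|_s .\tag{12}$$
To see this, restrict the centre of the ball to one cube of side $s$. Cut off $\psi$ using the finite range of $T_{i,s}$, and expand $f$ and $\psi$ in Fourier series on a cube of side $Cs$. The coefficients are $O((1+|n|)^{-d-2})$, $n\in\mathbb Z^d$. Each cut-off mode is $O(1+|n|)$ times a Lipschitz test function. The series converges absolutely, so (4) bounds the $L^p$ norm of this local supremum by $C\|T_{i,s}\|_s$. There are $O(s^{-3d})$ cubes, which gives (12).

Let $\nu$ be the measure $ds/s$ on $(0,1]$ plus counting measure on $\{2^{-n}:n\ge0\}$. Put
$$\mathcal N^2=\sum_{i\le N}\int(s^{-i\kappa_0}M_{i,s})^2\,\nu(ds).$$
Define $\mathcal N'$ from $T'$, and $\mathcal D$ from $T-T'$, in the same way. By Proposition 8 and (12) with $p$ large,
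$$\mathbb E\mathcal N^2+\mathbb E\mathcal N'^2\lesssim1,\qquad\mathbb E\mathcal D^2\lesssim(\varrho+\ell^{\kappa_2-\kappa_1})^2 .\tag{13}$$
The rest of this section is deterministic.

**Lemma 9.** There is $\eta>0$ with the following property. Suppose $\mathcal N\le A$, and let $r\le r_0(A)$ be dyadic. Then there are functions $w,U$ on $D(0,2r^{-2})$, with $C^\eta$ norms at most $C(A,r)$, such that
$$(\Delta+V)w=U\ \text{ in distributions},\qquad|w-1|\le\tfrac12,\qquad|U|\le r^{-2}.$$
With $T_r=\sum_{i\le N}T_{i,r}$, they satisfy
$$|\langle S_r,Vw\rangle-\langle S_r,T_r1\rangle|\lesssim A^2 .\tag{14}$$
If also $\mathcal N'\le A$, then $\|w-w'\|_\infty+\|U-U'\|_\infty\le C(A,r)\mathcal D$.

*Proof.* By (7),
$$s\partial_sT_s=T_sK_sT_s-E_s,\qquad E_s=\sum_{i,j\le N<i+j}T_{i,s}K_sT_{j,s}.$$
Let $\zeta$ be a cutoff equal to $1$ on $D(0,3r^{-2})$ and supported in $D(0,4r^{-2})$, with derivatives bounded uniformly in $r$. Solve
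$$w_s=1+\int_s^r\zeta K_tT_tw_t\,\frac{dt}t,\qquad0<s\le r .\tag{15}$$
On each interval $[s_0,r]$ this is a linear ODE with bounded coefficients in $C_b(\mathbb R^d)$. Its solution is smooth in $x$.

Testing against the derivatives of $K_s(x-\cdot)$ and $S_s(x-\cdot)$ gives
$$|\zeta K_sT_{i,s}\psi|_s+s^2|\zeta S_sT_{i,s}\psi|_s\lesssim M_{i,s}|\psi|_s .\tag{16}$$
Take $0<\eta<\min(1,\kappa_0,(N+1)\kappa_0-2)$. By Cauchy–Schwarz,
$$\int_0^rs^{-\eta}M_{i,s}\frac{ds}s\lesssim Ar^{\kappa_0-\eta},\qquad\int_0^rs^{-2-\eta}M_{i,s}M_{j,s}\frac{ds}s\lesssim A^2\quad(i+j>N).\tag{17}$$
Since $|\cdot|_s\le|\cdot|_t$ for $s\le t$, Gronwall's lemma gives $|w_s-1|_s\le\frac12$ when $r\le r_0(A)$. Since $\|\cdot\|_{C^\eta}\lesssim s^{-\eta}|\cdot|_s$, the functions $w_s$ converge in $C^\eta$ as $s\to0$. Call the limit $w$.

For small $r$, $\zeta=1$ at all points within range of $D(0,2r^{-2})$. Also $\Delta K_s=s\partial_sS_s$. So on that ball,
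$$s\partial_s(T_sw_s)=-E_sw_s,\qquad s\partial_s(\Delta w_s+S_sT_sw_s)=-S_sE_sw_s .$$
As $s\to0$, $T_sw_s\to Vw$ locally uniformly, because the $V_i$ are continuous and $\|G_s\|_{L^1}\to0$. Integrating from $0$ to $r$ gives
$$Vw=T_r1+\int_0^rE_sw_s\frac{ds}s,\qquad(\Delta+V)w=U:=S_rT_r1+\int_0^rS_sE_sw_s\frac{ds}s .$$
Applying (16) twice and then (17) gives the Hölder bound on $U$. It also gives $|U|\lesssim Ar^{\kappa_0-2}+A^2$, which is at most $r^{-2}$ for small $r$.

Splitting $S_r$ by a partition of unity at scale $s$ gives
$$|\langle S_r,E_sw_s\rangle|\lesssim s^{-2}\sum_{i+j>N}M_{i,s}M_{j,s},$$
and (14) follows from (17).

For the last claim, subtract the equations (15) for the two models, and likewise the two formulas for $U$. Each term then contains a factor $T-T'$ or $w_s-w_s'$. The claim follows from (16), (17) and Gronwall's lemma. ∎

**Proposition 10.** For all $A,t_0,\rho,\eta_1>0$ there is $\eta_2>0$ with the following property. If $\mathcal N,\mathcal N'\le A$ and $\mathcal D\le\eta_2$, then the solutions with potentials $V,V'$ and initial datum $\varphi$ differ by at most $\eta_1$ on $[0,t_0]\times D(0,\rho)$.

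*Proof.* If $\partial_tu=\Delta u+Vu$, then $v=u/w$ solves
$$w^2\partial_tv=\operatorname{div}(w^2\nabla v)+wUv .\tag{18}$$
We use two standard consequences of the Nash–Moser–Aronson theory (see [19]). Both are uniform over $\frac12\le w\le\frac32$.

- The diffusion with generator $w^{-2}\operatorname{div}(w^2\nabla\,\cdot)$ travels a distance $a$ by time $t$ with probability at most $Ce^{-ca^2/t}$.
- For bounded $U$, uniformly bounded weak solutions of (18) are locally equicontinuous. This holds up to $t=0$ if their initial data are equicontinuous.

*Localisation.* Let $B$ be Brownian motion with generator $\Delta$, and let $\tau_n$ be its exit time from $D(0,4^n)$. Take $w,U$ from Lemma 9 with $r=2^{-n-1}$. Since $\Delta w$ is continuous, $w$ is $C^1$ and Itô's formula applies to it. For $t<\tau_{n+1}$,
$$e^{\int_0^tV(B_s)ds}=\Big[\frac{w(B_t)}{w(B_0)}e^{-\int_0^t(\Delta w/w)(B_s)ds}\Big]\,\frac{w(B_0)}{w(B_t)}\,e^{\int_0^t(U/w)(B_s)ds}.$$
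Up to time $\tau_{n+1}$, the bracket is the Girsanov density of the diffusion above, with $w$ interpolated to $1$ outside $D(0,4^{n+1})$. Hence for $|x|\le4^n/2$ and $t\le t_0$,
$$\mathbb E_x\big[e^{\int_0^tV(B_s)ds};\ \tau_n\le t<\tau_{n+1}\big]\le C\exp\big(2t_04^{n+1}-c16^n/t_0\big).$$
This is summable in $n$. So for some $n$ depending only on $A,t_0,\rho,\eta_1,\varphi$, both solutions are within $\eta_1/3$ of the Dirichlet solutions on $D=D(0,4^n)$.

*Continuity.* The Dirichlet solution equals $wv$, where $v$ solves (18) in $D$ with initial datum $\varphi/w$ and zero boundary values. By Lemma 9, $(w,U)$ lies in a fixed compact subset of $C(\bar D)^2$ on which $\frac12\le w\le\frac32$.

The map $(w,U)\mapsto wv\in C([0,t_0]\times D)$ is continuous on that set. Indeed, along a convergent sequence of pairs, the solutions are bounded in $L^\infty$ and in $L^2(0,t_0;H_0^1)$, and they are locally equicontinuous. Every limit point is a weak solution of the limiting problem, and that solution is unique by the energy estimate.

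The map is therefore uniformly continuous. The last assertion of Lemma 9 completes the proof. ∎

## 5. Convergence

Let $X_\varepsilon=\lambda_\varepsilon\Phi(g(\cdot/\varepsilon))$. Put $X=\Xi_1$ if $\theta=\theta_1$, and $X=0$ if $\theta>\theta_1$. We need the classical limit theorems in a joint form.

**Lemma 11.** Tested against functions in $C_c^\infty$, the fields $X_\varepsilon$ and $(\xi_{k,\varepsilon})_{k\alpha<d}$ converge jointly in law, with all moments, to $X$ and $(\xi_k)$.

*Proof.* The covariance of $\xi_{1,\varepsilon}$ converges to $|x|^{-\alpha}$ and is bounded by $C|x|^{-\alpha}$. So for fixed $\rho>0$, the Wick powers of $S_\rho*\xi_{1,\varepsilon}$ converge jointly to those of $S_\rho*\xi_1$. For $k\alpha<d$, dominated convergence shows that
$$\langle f,\ \xi_{k,\varepsilon}-:\!(S_\rho*\xi_{1,\varepsilon})^k\!:\rangle\to0\quad\text{in }L^2$$
as $\varepsilon\to0$ and then $\rho\to0$. With (6), this settles every case except $\theta=\theta_1$ with $m\alpha\ge d$.

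In that case $m\ge2$. The covariance of $X_\varepsilon$ tends to $\sigma^2$ times the Dirac mass. Here $\sigma^2=\sum_nn!\,a_n^2\int R^n$ if $m\alpha>d$, and $\sigma^2=m!\,a_m^2|\mathbb S^{d-1}|$ if $m\alpha=d$. We have $\sigma>0$ because (R) makes $\hat R$ positive near the origin.

For any $a\in(0,\alpha]$ we have $|R(x/\varepsilon)|\lesssim(\varepsilon/|x|)^a$. So for $0<l<n$, the $l$-th contraction of the $n$-th chaos component has squared norm
$$\lesssim\lambda_\varepsilon^4\varepsilon^{2na}\int\big(|x_1-x_2||x_3-x_4|\big)^{-la}\big(|x_1-x_3||x_2-x_4|\big)^{-(n-l)a}dx,$$
the integral being over a bounded set. Take $a=d/n$ if $n\alpha=d$, and $a$ slightly larger than $d/n$ otherwise. Integrating first in $x_2,x_3$ shows that the integral is finite, and the prefactor tends to zero.

By the multivariate fourth moment theorem [17, Theorems 5.2.7 and 6.2.3], $(X_\varepsilon,\xi_{1,\varepsilon})$ converges to a pair of independent Gaussian fields. The approximation above extends the joint convergence to all $\xi_{k,\varepsilon}$. Moments converge by hypercontractivity. ∎

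**Lemma 12.** Fix $\ell$ and the couplings of a mollified model. As $\varepsilon\to0$, the coefficients $c_{i,k}$ converge to limits $c_{i,k}(\ell)$. The numbers $\varepsilon^{-y_k}q_k(Q_{i,1/\varepsilon})$, written in the units of Section 3, also converge.

*Proof.* The quantity $\varepsilon^{-y_k}q_k(T)$ is the coefficient of $h^k$ in the macroscopic $\mathbb E(T1)(0)$ after the substitution $g\to g+\varepsilon^{\alpha/2}h$. This substitution sends $\xi_{k,\varepsilon}$ to $\sum_j\binom kjh^j\xi_{k-j,\varepsilon}$. It sends $X_\varepsilon$ to $\sum_jh^jX_\varepsilon^{(j)}$, where
$$X_\varepsilon^{(j)}=\lambda_\varepsilon\varepsilon^{j\alpha/2}\sum_n\binom nj a_nH_{n-j}(g(\cdot/\varepsilon)).$$
Let $j\ge1$. If $\theta=y_m$, $m\alpha<d$ and $j\le m$, then (6) gives $X^{(j)}_\varepsilon-\binom mja_m\xi_{m-j,\varepsilon}\to0$ in $L^2$ after testing. In all other cases it gives $X^{(j)}_\varepsilon\to0$.

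By Lemma 11, all joint moments of these fields, mollified by $S_\ell$, converge boundedly. Both $J_{i,k}-c_{i,k}$ and $\varepsilon^{-y_k}q_k(Q_{i,1/\varepsilon})$ are polynomials in the lower-order $c$'s. The coefficients of these polynomials are integrals of such moments against products of $G_1$ and $K_1$. Induction on $i$ finishes the proof. ∎

**Proposition 13.** Suppose that the couplings of the original model converge as $\varepsilon\to0$. Give the mollified models the limiting couplings. Let $u^\ell$ be the solution with potential
$$S_\ell*\Big(X+\sum_{(i,k)\in\mathcal I}c_{i,k}(\ell)\xi_k\Big).$$
Then $u^\ell$ converges in probability to a limit $u$ as $\ell\to0$, and $u_\varepsilon\to u$ in law.

*Proof.* Let $u_{\varepsilon,\ell}$ be the solution for the mollified model. Let $\operatorname{dist}$ be a complete metric for locally uniform convergence. By (13) and Proposition 10,
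$$\lim_{\ell\to0}\limsup_{\varepsilon\to0}\mathbb P\big(\operatorname{dist}(u_\varepsilon,u_{\varepsilon,\ell})>\eta\big)=0\qquad\text{for all }\eta>0.\tag{19}$$
For fixed $\ell$, the mollified potentials are stationary, and they and their derivatives are bounded in every $L^p(\mathbb P)$. They are therefore tight for the norm $\sup_x|V(x)|/(1+|x|)$. The Feynman–Kac solution is continuous for this norm, by dominated convergence.

Lemmas 11 and 12 now give $(u_{\varepsilon,\ell},u_{\varepsilon,\ell'})\to(u^\ell,u^{\ell'})$ in law. By (19) and the portmanteau theorem, $(u^\ell)$ is Cauchy in probability. A second use of (19) gives $u_\varepsilon\to u$ in law. ∎

**Proof of Theorem 1(i).** Take $\theta=2-\gamma>\theta_*$, and take $V_i=\delta^ic_i$ in the units of Section 3. This means $C_\varepsilon=-\varepsilon^{-2}\sum_{i=2}^N\delta^ic_i$, and $T_{i,r}=\delta^i\bar T_{i,r}$. By (8) and Lemma 5(b), all couplings tend to zero. Also $X=0$, and all $X_\varepsilon^{(j)}$ tend to zero. Hence all $c_{i,k}(\ell)$ vanish, and Proposition 13 applies. ∎

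**Proof of the convergence in Theorem 1(ii).** Take $\theta=\theta_*$ and $V_i=\delta^ic_i$ for $i\theta<2$. If $N\theta=2$, the only pair of order $N$ in $\mathcal I$ is $(N,0)$, and we choose the constant $V_N$ so that $J_{N,0}=0$. We show by induction on $i$ that the other couplings
$$J_{i,k}=\delta^i\varepsilon^{-y_k}b_{i,k}(1/\varepsilon)$$
converge.

*Case $i\le i_*$.* Here (8) holds with $\beta<i\theta$, and $b_{i,k}(r)=b_{i,k}+O(r^{\beta-y_k})$. So $J_{i_*,k_*}\to b_{i_*,k_*}$, and the other couplings of these orders tend to zero.

*Case $i>i_*$ and $y_k=i\theta$.* Convergence follows from (NR).

*Case $i>i_*$ and $y_k>i\theta$.* By the definition of $\theta_*$ and of $c_i$, we have $b_{i,k}=0$. Write $\delta=\delta(\varepsilon)$, and put
$$p(\varepsilon)=\delta(\varepsilon)^i\varepsilon^{-y_k}q_k(\bar Q_{i,1/\varepsilon}).$$
Compare with the mollified model whose couplings of order below $i$ are the limits already found. By (10) and Lemma 5(a,b), $p(\varepsilon)$ differs by $o(1)+O(\ell^{\kappa_2-\kappa_1})$ from a quantity that converges by Lemma 12. Since $\ell$ is arbitrary, $p(\varepsilon)$ has a limit $p$. Integrate (7) from $1/\varepsilon$ to infinity and use dominated convergence:
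$$J_{i,k}=-\int_1^\infty\Big(\frac{\delta(\varepsilon)}{\delta(\varepsilon/t)}\Big)^it^{-y_k}\,p(\varepsilon/t)\,\frac{dt}t\longrightarrow-\frac p{y_k-i\theta}.$$

So Proposition 13 applies. If $i_*=1$, then $X=\Xi$. If $i_*>1$, then $X=0$, $c_{i,k}(\ell)=0$ for $i<i_*$, and the terms of order $i_*$ sum to $\Xi$. In both cases the terms of order $i>i_*$ form the sum in (3). ∎

## 6. Sharpness

Let $V^\varepsilon$ be the macroscopic potential of Theorem 1(ii), including its constant.

**Lemma 14.** Let $F:[0,t_0]\to[\frac12,2]$ be deterministic and continuous. Let $e_\varepsilon$ be arbitrary real numbers, and let $\eta_\varepsilon\to0$. Suppose that on an event $\mathcal E_\varepsilon$ the equation
$$\partial_t\tilde u=\Delta\tilde u+(V^\varepsilon+e_\varepsilon)\tilde u$$
has a continuous weak solution on $[0,t_0]\times D(0,2)$ with $|\tilde u-F|\le\eta_\varepsilon$. Then $\mathbb P(\mathcal E_\varepsilon)\to0$.

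*Proof.* Suppose that $\mathbb P(\mathcal E_\varepsilon)\ge2p>0$ along a sequence. By (13), choose $A$ so that $\mathcal E_\varepsilon\cap\{\mathcal N\le A\}$ has probability at least $p$. We work on this event.

Fix a dyadic $r\le r_0(A)$, and take $w,U$ from Lemma 9. Then $v=\tilde u/w$ solves (18) with $U+e_\varepsilon w$ in place of $U$, and $v$ lies between two positive constants. Let $\chi\in C_c^\infty(D(0,2))$ equal $1$ on $D(0,1)$. Testing with $\chi^2/v$ and with $\chi^2v$, and using Young's inequality, gives
$$e_\varepsilon\iint w^2\chi^2\le C(r),\qquad\frac12\iint w^2\chi^2|\nabla v|^2-e_\varepsilon\iint w^2\chi^2v^2\le C(r).$$
Hence $|e_\varepsilon|+\|\chi\nabla v\|_{L^2}\le C(r)$. Using one fixed value of $r$, we see that the sequence $e_\varepsilon$ is bounded.

Now test with $S_r$. Since $w^2\nabla v=-\tilde u^2\nabla(1/v)$, the gradient bound gives, as $\varepsilon\to0$,
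$$-\iint w^2\nabla v\cdot\nabla S_r=\iint F^2\,\nabla(1/v)\cdot\nabla S_r+o(1)=-\iint Fw\,\Delta S_r+o(1).$$
Since $U-\Delta w=V^\varepsilon w$, we obtain
$$\big(F(t_0)-F(0)\big)\langle S_r,w\rangle=\Big(\int_0^{t_0}F\Big)\langle S_r,(V^\varepsilon+e_\varepsilon)w\rangle+o(1).$$
By (14), there is a constant $C$ independent of $r$ such that, for small $\varepsilon$ in the sequence,
$$\mathbb P\big(|\langle S_r,T_r1\rangle|\le C\big)\ge p .\tag{20}$$

On the other hand, expand $\langle S_r,T_r1\rangle=\sum_i\langle S_r,T_{i,r}1\rangle$.

- By (8), the terms with $i<i_*$ tend to zero as $\varepsilon\to0$.
- By (8) and Lemma 11, the term $i=i_*$ converges in law to $\langle S_r,\Xi\rangle$. This has the law of $r^{i_*\theta-2}\langle S,\Xi\rangle$.
- By (9), the terms with $i>i_*$ have $L^2$ norm $\lesssim r^{(i_*+1)\kappa_2-2}$, uniformly in $\varepsilon$. This is $o(r^{i_*\theta-2})$ as $r\to0$.

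Since $i_*\theta<2$, letting $\varepsilon\to0$ and then $r\to0$ in (20) gives $\mathbb P(\langle S,\Xi\rangle=0)\ge p$. But a non-zero element of a Wiener chaos of positive order has a density [17, Theorem 2.10.1]. This is a contradiction. ∎

**End of the proof of Theorem 1(ii).** Let $\varphi\equiv1$ and suppose that $u$ is deterministic. By stationarity $u(t,x)=F(t)$, with $F(0)=1$. Then $u_\varepsilon\to F$ in probability, which contradicts Lemma 14 for small $t_0$. ∎

**Proof of Theorem 1(iii).** Let $\delta(\cdot)$ be the critical amplitude used in part (ii), and define $\varepsilon'$ by $\delta(\varepsilon')=\varepsilon^{2-\gamma}$. Since $0<2-\gamma<\theta_*$, both $\varepsilon'$ and $\rho=\varepsilon/\varepsilon'$ tend to zero.

Suppose a subsequential limit $u$ is not almost surely zero. Then $\mathbb P(u(t_1,x_1)\ne0)>0$ for some deterministic point with $t_1>0$. Put
$$\tilde u(t,x)=\frac{u_\varepsilon(t_1+\rho^2t,\ x_1+\rho x)}{u_\varepsilon(t_1,x_1)}.$$
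By tightness, there are $\eta_\varepsilon\to0$ such that $|\tilde u-1|\le\eta_\varepsilon$ on $[0,1]\times D(0,2)$ with probability bounded below. The function $\tilde u$ solves the equation with potential $V^{\varepsilon'}$ plus a deterministic constant, for a translate of $g$. This contradicts Lemma 14. ∎

## 7. The explicit phase diagrams

**Proof of Theorem 2.** Note that $2-y_1/2=1+\alpha/4$ and $y_1>0$. For $i\ge2$ and $k\ge1$ we have $y_k/i\le y_1/2$, with equality only for $(i,k)=(2,1)$.

In case (a), $\theta_1>y_1/2$. So $\theta_*=\theta_1$, and $\mathcal I$ contains no pair with $k\ge1$.

In cases (b) and (c), $d\ge3$ and $m\alpha>2$. Since $G_r\uparrow G$, dominated convergence gives
$$b_{2,1}(r)=2\int G_r(x)\,\mathbb E\big[\Phi(g(0))\Phi'(g(x))\big]dx=2\sum_n(n+1)!\,a_na_{n+1}\int G_rR^n\longrightarrow b .$$
Each $\int GR^n$ is positive, because $R^n$ is positive definite and $G$ is an integral of heat kernels.

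In case (b), it follows that $\theta_*=\theta_2=y_1/2$ and $\Xi=b\xi_1$. No pair with $i>2$ and $k\ge1$ lies in $\mathcal I$.

In case (c), $\theta_*=\theta_1=y_1/2$. The only pair in $\mathcal I$ with $k\ge1$ is $(2,1)$, so (NR) holds. The equality $m\alpha=d$ would force $d=3$ and $\alpha=2$, which is impossible for an integer $m$. So there is no logarithmic factor, and $J_{2,1}\to b$.

In the mollified model,
$$J_{2,1}-c_{2,1}=2\int G_1(x)\,\mathbb E\big[(S_\ell*X_\varepsilon)(0)\,(S_\ell*X_\varepsilon^{(1)})(x)\big]dx .$$
The limit of $X^{(1)}_\varepsilon$ is $ma_m\xi_{m-1}$ or $0$, and it is orthogonal to $X$. Hence $C_1(\ell)=b$. ∎

**Proof of Theorem 3.** By the symmetry $g\to-g$ and induction on $i$, the quantities $b_{i,k}(r)$, $J_{i,k}$ and $c_{i,k}$ vanish unless $k\equiv im\pmod2$. Consider the remaining pairs with $i\ge2$, $k\ge1$ and $y_k>0$. For even $k$, the ratio $y_k/i$ has its unique maximum at $(2,2)$. For odd $k$, which requires odd $m$, it has its unique maximum at $(3,1)$.

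We have
$$b_{2,2}(r)=m^2(m-1)!\int G_rR^{m-1}.$$
For odd $m\ge3$, the terms of $T_{3,r}$ containing $c_2$ contribute only to the coefficient of $h^m$. So $b_{3,1}(r)$ is the coefficient of $h$ in
$$\iint G_r(x)G_r(x-x')\,\mathbb E\big[H_m(g(0)+h)H_m(g(x)+h)H_m(g(x')+h)\big]dx\,dx' .$$
By Wick's formula, the coefficient of $h$ in the expectation is a sum of products of $R$ with positive coefficients. The sum is non-empty, because three vertices of degrees $m-1,m,m$ can be joined by edges of multiplicities $\frac{m-1}2,\frac{m-1}2,\frac{m+1}2$.

Since $R\ge0$, both $b_{2,2}(r)$ and, for odd $m$, $b_{3,1}(r)$ are positive and increasing in $r$. Their limits are therefore non-zero whenever the recursion uses them. Hence
$$\theta_*=\max(\theta_1,\ y_2/2,\ y_1/3),$$
with the last entry present only for odd $m$. This is the stated formula for $\gamma_c$.

If the minimum in that formula is below $2$ and is attained only once, no pair of the allowed parity with $i>i_*$ and $k\ge1$ lies in $\mathcal I$. This gives (NR) and $C_k=0$ for $k\ge1$. ∎
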